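\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-polyhedral Gromov norms from holomorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a word-hyperbolic group. The Gromov norm on $H_2(\Gamma;\R)$ measures the stable genus of homology classes. Its unit ball is a rational polyhedron for closed hyperbolic $3$-manifold groups (by Thurston and Gabai) and for hyperbolic graphs of free groups with cyclic edge groups (by Calegari). It has been an open problem whether this holds for every $\Gamma$.

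We show that it does not. For a closed complex hyperbolic surface, the unit ball is a polyhedron only when the second Betti number is one. In every complex dimension $n\geq 2$, the dual norm grows quadratically when the K\"ahler class is perturbed by the real part of a holomorphic $2$-form. We also prove that the Gromov norm is differentiable at the class dual to the K\"ahler class, and that this class may have no extremal surface. The proofs represent bounded classes by integration over ideal triangles and study the resulting transform by Fourier analysis.
\end{abstract}

\maketitle

\section{Introduction}

The Gromov norm $\|\cdot\|_1$, introduced in \cite{Gro}, records how many simplices are needed to represent a real homology class. In degree $2$ it has a concrete meaning. If $X$ is a space and $A\in H_2(X;\Q)$, then $\|A\|_1$ is the infimum of $-2\chi(S)/k$ over all maps $S\to X$ representing $kA$, where $k>0$ and $S$ is a closed oriented surface without spherical components (see e.g.~\cite{scl}). A surface attaining the infimum is called \emph{extremal}. We call a norm on a finite-dimensional space \emph{polyhedral} if its unit ball is the convex hull of finitely many points.

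For closed hyperbolic $3$-manifolds, Gabai \cite{Gab} proved that the Gromov norm is twice the Thurston norm \cite{Thu86}. Hence its unit ball is a rational polyhedron, and every rational class has an extremal surface. Calegari \cite{Cal08} reached the same two conclusions for word-hyperbolic graphs of free groups with cyclic edge groups, using his rationality theorem for stable commutator length \cite{Cal09}.

It is natural to ask whether these conclusions hold for all word-hyperbolic groups. The problem arose in the homological approach to Gromov's surface subgroup question (see Calegari \cite{Cal08} and Calegari--Walker \cite{CW}). Extremal surfaces are $\pi_1$-injective, so a positive answer would give a surface subgroup in every word-hyperbolic group with non-zero second Betti number. Zhuang \cite{Zhu} found finitely presented groups with irrational stable commutator length, but these groups are not hyperbolic. To our knowledge, no hyperbolic counterexample to either conclusion was known.

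In this paper we answer the question in the negative. Recall that a \emph{fake projective plane} is a closed complex hyperbolic surface with the Betti numbers of $\C\mathbb{P}^2$.

\begin{thmintro}\label{main}
Let $M$ be a closed complex hyperbolic manifold of complex dimension $2$. Then the Gromov norm on $H_2(M;\R)$ is polyhedral if and only if $M$ is a fake projective plane, that is, if and only if $b_2(M)=1$.
\end{thmintro}

We can also say where polyhedrality breaks down. Let $M$ be a closed complex hyperbolic manifold of complex dimension $n$ and holomorphic sectional curvature $-1$. Let $\omega$ be its K\"ahler form, and set $\kappa=[\omega/\pi]$. Define $P\in H_2(M;\R)$ by
\begin{equation}\label{eq:P}
\langle a,P\rangle=\frac{\langle a\cup\kappa^{n-1},[M]\rangle}{\langle\kappa^n,[M]\rangle}\qquad\text{for all } a\in H^2(M;\R).
\end{equation}
Since $\kappa=\frac{4}{n+1}c_1(K_M)$, both $\kappa$ and $P$ are rational.

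\begin{thmintro}\label{local}
Let $M$ be a closed complex hyperbolic manifold of complex dimension $n\geq2$.
\begin{enumerate}
\item We have $\|P\|_1=1$, and $\|P+A\|_1=1+\langle\kappa,A\rangle+o(\|A\|_1)$ as $A\to0$.
\item If some holomorphic $2$-form has a non-zero period on $A\in H_2(M;\R)$, then $\|P+tA\|_1>1+t\langle\kappa,A\rangle$ for all $t\neq0$. Hence the Gromov norm is not polyhedral on the plane spanned by $P$ and $A$.
\item If $M$ contains no closed immersed totally geodesic complex curve, then $P$ has no extremal surface.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{groups}
There is a torsion-free word-hyperbolic group $\Gamma$ such that the Gromov norm is not polyhedral on some rational plane of $H_2(\Gamma;\R)$, and some class in $H_2(\Gamma;\Q)$ has no extremal surface.
\end{corintro}

Our strategy comes from the work of Dall'Ara, Frigerio and Had\v{z}iosmanovi\'c \cite{DFH}. Building on Barge--Ghys \cite{BG} and Burger--Monod \cite{BM}, they represent the bounded class of a closed $2$-form by its integrals over ideal triangles. A question in bounded cohomology then becomes a question about this \emph{ideal triangle transform}, which they answer by Fourier analysis. They use the method to decide when a class on a real hyperbolic manifold vanishes. We use it in complex hyperbolic space to estimate the norm $\|\cdot\|_\infty$ on $H^2(M;\R)$ dual to the Gromov norm. Theorem~\ref{main} is a quick consequence of the following:

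\begin{thmintro}\label{quadratic}
Let $M$ be as in Theorem~\ref{local}, and let $\Omega\neq0$ be a holomorphic $2$-form on $M$. There are constants $C_1,C_2>0$ such that, for all sufficiently small $t\in\R$,
\[
1+C_1t^2\ \leq\ \|\kappa+t[\re\Omega]\|_\infty\ \leq\ 1+C_2t^2 .
\]
\end{thmintro}

The exponent $2$ arises as follows. The integral of $\omega$ is largest on the ideal triangles lying in a complex geodesic, and on these the integral of $\Omega$ vanishes. Tilting such a triangle by a small amount $s$ loses about $s^2$ from the first integral and gains at most a multiple of $s$ from the second. This gives the upper bound.

For the lower bound we must show that no other bounded representative of the class does much better. We average over all translates of a tilted triangle, as in Thurston's smearing \cite{Thu79}, but with a weight built from $\Omega$. The weight has mean zero under the rotations about every complex geodesic, and this makes the average depend only on the ordinary cohomology class. Because $\Omega$ is holomorphic, Fourier series on compact tori replace the Tauberian theorem used in \cite{DFH}.

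Theorem~\ref{quadratic} says nothing about directions of Hodge type $(1,1)$. To get differentiability in all directions, and hence a statement on rational planes, we prove the following:

\begin{thmintro}\label{unique}
Let $M$ be as in Theorem~\ref{local}. The bounded class defined by $\omega/\pi$ is the only element of $H^2_b(M;\R)$ which has norm at most $1$ and takes the value $1$ on $P$.
\end{thmintro}

The equality $\|\kappa\|_\infty=1$ is known \cite{DT}, and so is the averaging formula behind $\|P\|_1=1$, which is due to Burger and Iozzi \cite{BI07,BI08}. For bounded classes pulled back from Hermitian Lie groups, the equality case in Theorem~\ref{unique} is the subject of the theory of maximal representations \cite{BI08,Poz,KM}. Here the class is arbitrary, so no boundary map or Higgs bundle is available. Theorem~\ref{unique} is closer in spirit to Calegari's theorem \cite{faces} that the rotation quasimorphism is the unique extremal one for the boundary of a hyperbolic surface.

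We do not decide whether the Gromov norm of a rational class in a word-hyperbolic group can be irrational. The rationality of stable commutator length in such groups is not addressed either.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:boundary} we express the dual norm through cocycles on the sphere at infinity, and we study weighted averages of these cocycles. Section~\ref{sec:extremal} deals with extremal surfaces. Theorem~\ref{quadratic} is proved in Section~\ref{sec:transform} and Theorem~\ref{unique} in Section~\ref{sec:unique}. The last section contains the proofs of Theorems~\ref{main} and~\ref{local} and of Corollary~\ref{groups}. The proof of Theorem~\ref{main} does not use Sections~\ref{sec:extremal} and~\ref{sec:unique}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Gromov norm and its dual}
Coefficients are real unless otherwise stated. Let $M$ be a closed negatively curved manifold. For $A\in H_2(M)$, the number $\|A\|_1$ is the infimum of the $\ell^1$-norms of the singular cycles representing $A$. For $a\in H^2(M)$, the number $\|a\|_\infty$ is the infimum of the supremum norms of the singular cocycles representing $a$.

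Straightening shows that every class in $H^2(M)$ is bounded. By the Hahn--Banach theorem, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are dual norms, and the infimum defining $\|a\|_\infty$ is attained (see \cite{Gro,Fri}). In particular, one of the two norms is polyhedral if and only if the other is. A polyhedral norm is piecewise affine, with finitely many pieces, on every affine line.

\subsection{Complex hyperbolic space}
Let $\B^n\subset\C^n$, $n\geq2$, be the unit ball, with the complete K\"ahler metric of holomorphic sectional curvature $-1$. Its sectional curvatures lie in $[-1,-1/4]$. We write $G=\mathrm{PU}(n,1)$ for its group of biholomorphisms, and we regard $\B^2$ as the subset $z_3=\dots=z_n=0$. From now on $M=\Gamma\backslash\B^n$, where $\Gamma<G$ is a torsion-free cocompact lattice. Forms on $M$ are identified with their lifts. We set $Y=\Gamma\backslash G$ and denote by $dg$ its right-invariant probability measure.

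A \emph{complex geodesic} is a non-empty intersection of $\B^n$ with a complex affine line, and its boundary circle is a \emph{chain}. The group $G$ acts transitively on complex geodesics, and on pairs of distinct points of $\partial\B^n$. Each complex geodesic $D$ is fixed pointwise by a circle $R_D<G$ of rotations, conjugate to the group of maps
\begin{equation}\label{eq:rot}
(z_1,z_2,\dots,z_n)\longmapsto(z_1,e^{i\theta}z_2,\dots,e^{i\theta}z_n).
\end{equation}

Let $\calT$ be the space of triples of distinct points of $\partial\B^n$. The integral of $\omega/\pi$ over an ideal triangle with vertices $(x,y,z)\in\calT$ is the normalized Cartan invariant
\[
c_0(x,y,z)=\frac2\pi\arg\big((1-x\cdot\bar y)(1-y\cdot\bar z)(1-z\cdot\bar x)\big)\in[-1,1].
\]
Two triples lie in the same $G$-orbit if and only if they have the same invariant. Moreover, $c_0=1$ exactly on the positively oriented triples contained in a chain. For these facts see \cite[Section 7.1]{Gol99}.

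For $s\in[0,1]$, consider the following triple in $\partial\B^2$:
\[
T_s=\left((-1,0),\ (1,0),\ \Big(i\,\frac{1-s^2}{1+s^2},\frac{2s}{1+s^2}\Big)\right).
\]
We have $c_0(T_s)=\frac4\pi\arctan\frac{1-s^2}{1+s^2}=1-\frac4\pi\arctan s^2$, so that
\begin{equation}\label{eq:cartan}
c_0(T_s)\geq0,\qquad 1-\frac4\pi s^2\leq c_0(T_s)\leq1-s^2 .
\end{equation}
Up to exchanging two vertices, every element of $\calT$ equals $gT_s$ for some $g\in G$ and $s\in[0,1]$.

\section{Boundary cocycles and their averages}\label{sec:boundary}

\subsection{Cocycles on the sphere at infinity}
Let $\calZ$ be the space of $\Gamma$-invariant alternating cocycles in $L^\infty((\partial\B^n)^3)$, for the homogeneous coboundary $\delta$. The action of $\Gamma$ on $\partial\B^n$ is amenable and doubly ergodic. By \cite[Theorem 2]{BM}, $\calZ$ is therefore isometrically isomorphic to $H^2_b(\Gamma)$, and hence to $H^2_b(M)$ by \cite{Gro}. We write $[c]\in H^2(M)$ for the \emph{ordinary} class determined by $c\in\calZ$. Thus
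\begin{equation}\label{eq:dual}
\|a\|_\infty=\min\{\|c\|_\infty : c\in\calZ,\ [c]=a\}\qquad\text{for all } a\in H^2(M).
\end{equation}

The class $[c]$ can be described as follows. The continuous $\Gamma$-invariant functions on $(\B^n)^{\bullet+1}$ compute $H^\bullet(M)$, and the bounded ones compute $H_b^\bullet(M)$ (see \cite[Chapter 7]{Mon}). For $p\in\B^n$, let $\nu_p$ be the probability measure on $\partial\B^n$ invariant under the stabilizer of $p$ in $G$. The Poisson transform
\[
\widehat c(p_0,p_1,p_2)=\int c\ d(\nu_{p_0}\otimes\nu_{p_1}\otimes\nu_{p_2})
\]
is part of an equivariant chain map extending the identity of $\R$. Hence $\widehat c$ represents $[c]$. We recall that the Poisson transform is injective on $L^\infty$.

Let $\alpha$ be a bounded closed $2$-form on $\B^n$, possibly complex-valued. For $p_0,p_1,p_2\in\B^n$, let $c_\alpha(p_0,p_1,p_2)$ be the integral of $\alpha$ over any filling of the geodesic triangle with these vertices. The next lemma is the counterpart of \cite[Lemma 3.10]{BG} and \cite[Section 4]{DFH} in our setting.

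\begin{lemma}\label{lem:forms}
The function $c_\alpha$ extends to a bounded continuous alternating cocycle on the set of triples of $\overline{\B^n}$ in which no boundary point is repeated. If $\alpha$ is real and $\Gamma$-invariant, then $c_\alpha|_{\calT}$ belongs to $\calZ$ and $[c_\alpha|_{\calT}]=[\alpha]$.
\end{lemma}

\begin{proof}
Since the curvature is at most $-1/4$, a geodesic cone over a geodesic segment of length $\ell$ has area at most $\min\{4\pi,2\ell\}$. In particular $c_\alpha$ is bounded.

Fix a triple as in the statement, and let $\varepsilon>0$. The two sides ending at an ideal vertex contain points at distance less than $\varepsilon$ from each other. Cutting off each ideal vertex along a segment joining two such points leaves a compact geodesic polygon. A finite triangle close to our triple can be cut in the same way, into a polygon close to the previous one and at most three triangles with a side shorter than $\varepsilon$. Hence all limit values of $c_\alpha$ at our triple lie within $6\varepsilon\|\alpha\|_\infty$ of a single number. This gives the continuous extension, and the cocycle identity passes to the limit.

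Now let $\alpha$ be real and invariant. Writing a measure in place of a variable to denote integration, set $b(p,q)=c_\alpha(p,\nu_p,\nu_q)-c_\alpha(p,q,\nu_q)$. This function is continuous and invariant. The cocycle identity gives $\delta b=\widehat{c_\alpha}-c_\alpha$ on $(\B^n)^3$. Since the restriction of $c_\alpha$ to $(\B^n)^3$ represents $[\alpha]$, we are done.
\end{proof}

Following \cite{DFH}, we call $c_\alpha|_{\calT}$ the \emph{ideal triangle transform} of $\alpha$. We denote it simply by $c_\alpha$. For instance, $c_0=c_{\omega/\pi}$.

\subsection{Weighted averages}
For $c\in\calZ$ and a continuous function $f\colon Y\to\C$, define $c^f\in L^\infty((\partial\B^n)^3)$ by
\[
c^f(T)=\int_Y f(g)\,c(gT)\,dg .
\]

\begin{defn}
A continuous function $f\colon Y\to\C$ is \emph{balanced} if $\int_{R_D}f(gr)\,dr=0$ for every $g\in Y$ and every complex geodesic $D$.
\end{defn}

\begin{lemma}\label{lem:exact}
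Let $c\in\calZ$ satisfy $[c]=0$. If $f$ is constant or balanced, then $c^f=0$.
\end{lemma}

\begin{proof}
We have $\widehat c=\delta b$ for a continuous invariant function $b$ on $\B^n\times\B^n$. Since $\widehat c$ is alternating, we may take $b$ antisymmetric. The Poisson transform of $c^f$ is $\delta b^f$, where
\[
b^f(p,q)=\int_Yf(g)\,b(gp,gq)\,dg .
\]
It is therefore enough to show that $b^f=0$.

Suppose that $f$ is constant. Some element of $G$ exchanges $p$ and $q$, so the invariance of $dg$ gives $b^f(p,q)=b^f(q,p)=-b^f(p,q)$.

Suppose that $f$ is balanced, and let $D$ be a complex geodesic containing $p$ and $q$. The function $g\mapsto b(gp,gq)$ is right $R_D$-invariant. We may thus replace $f$ by its average over $R_D$, which is zero.
\end{proof}

The constant weight gives the formula of Burger and Iozzi \cite{BI07,BI08}.

\begin{prop}\label{prop:transfer}
For every $c\in\calZ$ we have $c^1=\langle[c],P\rangle\,c_0$. Moreover, $\|P\|_1=\|\kappa\|_\infty=1$.
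\end{prop}

\begin{proof}
By Lemmas~\ref{lem:forms} and~\ref{lem:exact}, we may assume that $c=c_\alpha$ for a closed form $\alpha$ on $M$. Then $c^1$ is the ideal triangle transform of $\int_Yg^*\alpha\,dg$. This form is $G$-invariant, so it equals $\tau\omega/\pi$ for some $\tau\in\R$. Taking the wedge product with $\omega^{n-1}$, we find
\[
\tau=\pi\,\frac{\int_M\alpha\wedge\omega^{n-1}}{\int_M\omega^n}=\langle[\alpha],P\rangle .
\]
Since $\|c^1\|_\infty\leq\|c\|_\infty$ and $\|c_0\|_\infty=1$, equation~\eqref{eq:dual} gives $\|P\|_1\leq1$ and $\|\kappa\|_\infty\leq1$. Both are equalities because $\langle\kappa,P\rangle=1$.
\end{proof}

\section{Extremal surfaces need not exist}\label{sec:extremal}

Once $\|P\|_1$ is known, the question of extremal surfaces is settled by the following result of Toledo and Goldman.

\begin{thm}[\cite{Tol,Gol88}]\label{thm:toledo}
Let $S$ be a closed connected oriented surface of genus at least $2$, and let $\varphi\colon S\to M$ satisfy $\langle\kappa,\varphi_*[S]\rangle=-2\chi(S)$. Then $\varphi_*\pi_1(S)$ preserves a complex geodesic, and the resulting action of $\pi_1(S)$ on it is faithful, discrete and cocompact.
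\end{thm}

\begin{prop}\label{prop:extremal}
If $P$ has an extremal surface, then $M$ contains a closed immersed totally geodesic complex curve.
\end{prop}

\begin{proof}
Let $\varphi\colon S\to M$ be extremal, with $\varphi_*[S]=kP$, and let $S_j$ be the components of $S$. By Proposition~\ref{prop:transfer},
\[
\sum_j\langle\kappa,\varphi_*[S_j]\rangle=k=k\|P\|_1=\sum_j-2\chi(S_j).
\]
Since $\|\kappa\|_\infty=1$, each term on the left is at most the corresponding term on the right. So equality holds for each $j$. Some $S_j$ has genus at least $2$, and Theorem~\ref{thm:toledo} applies to it.
\end{proof}

The following fact is well known. We include the short argument.

\begin{lemma}\label{lem:division}
There is a closed complex hyperbolic surface which contains no closed immersed totally geodesic complex curve.
\end{lemma}

\begin{proof}
Take a torsion-free arithmetic lattice $\Gamma<\mathrm{PU}(2,1)$ of the second type (see e.g.~\cite{PY}). It is cocompact, and it lies in the image of $\mathcal D^\times$ in $\mathrm{PGL}_3(\C)$. Here $\mathcal D$ is a central division algebra of dimension $9$ over a number field $E\subset\C$, and $\mathcal D\otimes_E\C=M_3(\C)$.

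Every $E$-subalgebra of $\mathcal D$ is a division algebra of dimension $1$, $3$ or $9$, and it is commutative in the first two cases. Hence two non-commuting elements of $\mathcal D$ generate $M_3(\C)$ over $\C$. It follows that no non-abelian subgroup of $\Gamma$ preserves a complex geodesic. A closed totally geodesic curve would give such a subgroup.
\end{proof}

\section{The ideal triangle transform of a holomorphic form}\label{sec:transform}

Fix a holomorphic $2$-form $\Omega\neq0$ on $M$. It is closed, since $M$ is compact and K\"ahler. Let $e_1,e_2$ be the first two basis vectors of $T_0\B^n=\C^n$, and define
\[
F\colon Y\to\C,\qquad F(g)=(g^*\Omega)_0(e_1,e_2).
\]
Since $G$ acts transitively on unitary frames, $F$ is not identically zero.

\subsection{Fourier series on compact tori}
Every holomorphic $2$-form on $\B^n$ is the sum of a Taylor series in the monomials $z^I\,dz_j\wedge dz_l$, $j<l$. Each monomial is an eigenvector for the diagonal unitary matrices.

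\begin{lemma}\label{lem:balanced}
The functions $F$ and $\overline F$ are balanced. In particular, $\int_YF\,dg=0$.
\end{lemma}

\begin{proof}
The number $\int_{R_D}F(gr)\,dr$ is a coefficient of the form $\int_{R_D}r^*(g^*\Omega)\,dr$, which is holomorphic and $R_D$-invariant. Every monomial $z^I\,dz_j\wedge dz_l$ has strictly positive weight for the circle~\eqref{eq:rot}, because $l\geq2$. So this circle fixes no non-zero holomorphic $2$-form, and neither does its conjugate $R_D$.
\end{proof}

The transform of a holomorphic form can be computed on Euclidean triangles. Let $\Delta$ be the standard triangle, with barycentric coordinates $t=(t_0,t_1,t_2)$ and measure $dt=dt_1\,dt_2$.

\begin{lemma}\label{lem:affine}
Let $\Psi$ be a bounded closed holomorphic $2$-form on $\B^n$. For $p_0,p_1,p_2\in\B^n$ we have
\[
c_\Psi(p_0,p_1,p_2)=\int_\Delta\Psi_{t_0p_0+t_1p_1+t_2p_2}(p_1-p_0,\,p_2-p_0)\,dt .
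\]
\end{lemma}

\begin{proof}
The geodesic segment and the Euclidean segment between two points lie in a common complex geodesic. The restriction of $\Psi$ to this disc is zero, so a primitive of $\Psi$ has the same integral along the two segments. Now apply Stokes' theorem.
\end{proof}

\begin{prop}\label{prop:fourier}
For every $(x,y,z)\in\calT$,
\[
\int_Y\overline{F(g)}\;c_{\re\Omega}(gx,gy,gz)\,dg=\frac{\|F\|_2^2}{4}\,(dz_1\wedge dz_2)(y-x,\,z-x).
\]
\end{prop}

\begin{proof}
Consider the bounded closed holomorphic forms
\[
\Psi=\int_Y\overline{F(g)}\,g^*\Omega\,dg,\qquad \Psi'=\int_YF(g)\,g^*\Omega\,dg .
\]
The left-hand side of the statement equals $\frac12(c_\Psi+\overline{c_{\Psi'}})(x,y,z)$. This follows from Fubini's theorem for finite triangles, and then from bounded convergence for ideal ones.

Let $u=\mathrm{diag}(u_1,\dots,u_n)$ be unitary. Then $F(gu)=u_1u_2F(g)$, and the invariance of $dg$ gives
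\[
u^*\Psi=u_1u_2\,\Psi,\qquad u^*\Psi'=(u_1u_2)^{-1}\,\Psi' .
\]
The only monomial with the first character is $dz_1\wedge dz_2$, and no monomial has the second. Hence $\Psi'=0$, and $\Psi$ is a constant multiple of $dz_1\wedge dz_2$. The constant is $\Psi_0(e_1,e_2)=\|F\|_2^2$. Since $\Delta$ has measure $1/2$, the result follows from Lemma~\ref{lem:affine} and the continuity of $c_\Psi$.
\end{proof}

\subsection{Triangles close to a chain}

\begin{prop}\label{prop:upper}
For all $g\in G$ and $s\in[0,1]$ we have $|c_\Omega(gT_s)|\leq2\pi\|F\|_\infty\,s$.
\end{prop}

\begin{proof}
Write the restriction of $g^*\Omega$ to $\B^2$ as $h\,dz_1\wedge dz_2$. Given $p\in\B^2$, choose $g_p\in G$ preserving $\B^2$ with $g_p(0)=p$. The complex Jacobian of $g_p|_{\B^2}$ at $0$ has modulus $(1-|p|^2)^{3/2}$. Therefore
\[
|h(p)|\,(1-|p|^2)^{3/2}=|F(gg_p)|\leq\|F\|_\infty .
\]
Let $T_s=(x_0,x_1,x_2)$ and $p(t)=\sum t_jx_j$. Then
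\begin{equation}\label{eq:det}
(dz_1\wedge dz_2)(x_1-x_0,\,x_2-x_0)=\frac{4s}{1+s^2}\in[2s,4s]
\end{equation}
and
\[
1-|p(t)|^2=\sum_{j<l}t_jt_l|x_j-x_l|^2=4t_0t_1+2t_2(1-t_2).
\]
With the substitution $u=1-t_2$, $v=t_1-t_0$, we get
\begin{align*}
\int_\Delta\frac{dt}{(1-|p(t)|^2)^{3/2}}
&=\frac12\int_0^1\int_{-u}^u\frac{dv\,du}{(2u-u^2-v^2)^{3/2}}\\
&=\int_0^1\frac{du}{(2-u)\sqrt{2u(1-u)}}=\frac\pi2 .
\end{align*}
For $0<r<1$, Lemma~\ref{lem:affine} now gives $|c_{g^*\Omega}(rx_0,rx_1,rx_2)|\leq4s\cdot\frac\pi2\|F\|_\infty$. We conclude by letting $r\to1$.
\end{proof}

\subsection{Proof of Theorem~\ref{quadratic}}
We show that, if $\|F\|_\infty\leq1$, then
\begin{equation}\label{eq:explicit}
1+\frac{\pi}{64}\,\frac{\|F\|_2^4}{\|F\|_\infty^2}\ \leq\ \|\kappa+[\re\Omega]\|_\infty\ \leq\ 1+\pi^2\|F\|_\infty^2 .
\end{equation}
The theorem follows by applying this to $t\Omega$.

By Lemma~\ref{lem:forms}, the cocycle $c_0+c_{\re\Omega}$ represents $\kappa+[\re\Omega]$. By~\eqref{eq:cartan} and Proposition~\ref{prop:upper}, its absolute value at $gT_s$ is at most
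\[
1-s^2+2\pi\|F\|_\infty s\leq1+\pi^2\|F\|_\infty^2 .
\]
Together with~\eqref{eq:dual}, this proves the upper bound.

For the lower bound, take any $c\in\calZ$ with $[c]=\kappa+[\re\Omega]$, and set $N=\|c\|_\infty$. Since $\Omega\wedge\omega^{n-1}=0$, we have $\langle[c],P\rangle=1$. So $c^1=c_0$ by Proposition~\ref{prop:transfer}. For almost every $T$, the function $g\mapsto N-c(gT)$ is non-negative almost everywhere. Since $F$ has mean zero, for almost every $T$ we get
\begin{equation}\label{eq:positivity}
|c^{\overline F}(T)|=\left|\int_Y\overline{F(g)}\,\big(N-c(gT)\big)\,dg\right|\leq\|F\|_\infty\big(N-c_0(T)\big).
\end{equation}

On the other hand, $c-c_0-c_{\re\Omega}$ has trivial ordinary class and $\overline F$ is balanced. Also $c_0^{\overline F}=0$, because $c_0$ is $G$-invariant. Lemma~\ref{lem:exact} therefore gives $c^{\overline F}=(c_{\re\Omega})^{\overline F}$. By Proposition~\ref{prop:fourier}, inequality~\eqref{eq:positivity} becomes
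\[
N\geq c_0(x,y,z)+\frac m4\,\big|(dz_1\wedge dz_2)(y-x,z-x)\big|,\qquad m=\frac{\|F\|_2^2}{\|F\|_\infty}\leq1 .
\]
The right-hand side is continuous on $\calT$, so this holds for every triple. Evaluating at $T_s$ and using~\eqref{eq:cartan} and~\eqref{eq:det}, we obtain
\[
N\geq1-\frac4\pi s^2+\frac m2\,s .
\]
The choice $s=\pi m/16$ gives $N\geq1+\pi m^2/64$. By~\eqref{eq:dual}, this proves~\eqref{eq:explicit}.\qed

\section{Uniqueness of the extremal cocycle}\label{sec:unique}

In this section we prove Theorem~\ref{unique}. After smoothing, an extremal cocycle attains its maximum on every positively oriented triple in a chain. We show that its Hessians at these triples are encoded by a closed $2$-form on the space of chains. An ergodic argument then shows that this form is invariant.

\subsection{Cocycles and forms on the space of chains}
In this subsection we work in $\B^2$. We identify it with the set of negative lines for the Hermitian form $|Z_2|^2-\im(Z_1\overline{Z_0})$, and we let $H\cong\mathrm{SU}(2,1)$ be the special unitary group of this form. In the coordinates $\zeta=Z_1/Z_0$, $w=Z_2/Z_0$, the boundary consists of the hypersurface $\im\zeta=|w|^2$ and the point $\infty=[0:1:0]$. We will use the boundary points
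\[
o=(0,0),\qquad z_e=(1+i|e|^2,\,e)\quad(e\in\C).
\]
The triple $(\infty,o,z_0)$ is positively oriented on the chain $C_0=\{w=0\}$.

Let $L<H$ be the copy of $\mathrm{SL}_2(\R)$ acting on $(Z_0,Z_1)$. Denoting the elementary matrices by $E_{jl}$, we set
\[
X_e=eE_{20}+2i\bar eE_{12}\in\operatorname{Lie}(H),\qquad\exp(X_e)(\zeta,w)=(\zeta+2i\bar ew+i|e|^2,\ w+e).
\]

Let $\calC$ be the space of chains, on which $H$ acts transitively. Polarity identifies $\calC$ with the complement of the closed ball in $\C\mathbb P^2$. This is a disc bundle over $\C\mathbb P^1$, so $\calC$ is simply connected. We denote by $C_{xy}$ the chain through two distinct points $x,y$, and by $\Sigma_x\cong\C$ the set of chains through $x$. If $x\neq y$, then $\Sigma_x$ and $\Sigma_y$ meet transversally at $C_{xy}$.

\begin{defn}
We denote by $\calV$ the space of functions $u=\delta k$ on triples of distinct points of $\partial\B^2$ such that:
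\begin{itemize}
\item $k$ is a smooth real antisymmetric function on pairs of distinct points;
\item $u$ and its differential vanish at every triple contained in a chain.
\end{itemize}
For $u\in\calV$, we denote by $Q_u$ the Hessian at $0$ of the function $e\mapsto u(\infty,o,z_e)$. It is a real symmetric bilinear form on $\C$.
\end{defn}

\begin{lemma}\label{lem:eta}
For every $u\in\calV$ there is a smooth $1$-form $\eta$ on $\calC$ with the following properties. Its restriction to each $\Sigma_x$ is exact. Moreover, $u(x,y,z)$ is the integral of $\eta$ along any loop which runs from $C_{xy}$ to $C_{zx}$ in $\Sigma_x$, then to $C_{yz}$ in $\Sigma_z$, and then back to $C_{xy}$ in $\Sigma_y$.
\end{lemma}

\begin{proof}
Write $u=\delta k$. We first construct a smooth function $\beta$ on the manifold $\{(C,x):x\in C\}$ such that
\begin{equation}\label{eq:beta}
k(x,y)=\beta(C_{xy},y)-\beta(C_{xy},x).
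\end{equation}
Locally on $\calC$, choose distinct points $w_1,w_2\in C$ depending smoothly on $C$. Set $\beta(C,x)=k(w_1,x)$ if $x\neq w_1$, and $\beta(C,x)=k(w_1,w_2)+k(w_2,x)$ if $x\neq w_2$. Since $u$ vanishes on chains, the two definitions agree and~\eqref{eq:beta} holds. A partition of unity on $\calC$ gives a global $\beta$. From~\eqref{eq:beta} we get
\begin{equation}\label{eq:loop}
\begin{aligned}
u(x,y,z)={}&[\beta(C_{zx},x)-\beta(C_{xy},x)]+[\beta(C_{yz},z)-\beta(C_{zx},z)]\\
&+[\beta(C_{xy},y)-\beta(C_{yz},y)].
\end{aligned}
\end{equation}

Fix a chain $C$. For $x\in C$, let $\eta_x$ be the differential at $C$ of the function $\beta(\cdot,x)$ on $\Sigma_x$. Choose distinct $x,y\in C$. Let $\eta_C$ be the linear form on $T_C\calC=T_C\Sigma_x\oplus T_C\Sigma_y$ which extends $\eta_x$ and $\eta_y$. We claim that it extends $\eta_z$ for every other $z\in C$.

Let $z(t)$ be a curve in $\partial\B^2$ with $z(0)=z$. Let $v\in T_C\Sigma_x$ and $v'\in T_C\Sigma_y$ be the initial velocities of $C_{z(t)x}$ and $C_{yz(t)}$. Both chains pass through $z(t)$, so $v'-v\in T_C\Sigma_z$. Differentiating~\eqref{eq:loop} and using that $du$ vanishes at $(x,y,z)$, we find
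\[
0=\eta_x(v)+\eta_z(v'-v)-\eta_y(v'),
\]
that is, $\eta_z(v'-v)=\eta_C(v'-v)$. The map $z\mapsto C_{zx}$ is a submersion onto $\Sigma_x$, since for $x=\infty$ it is the map $(\zeta,w)\mapsto w$. So $v$ is arbitrary, and the vectors $v'-v$ fill the real plane $T_C\Sigma_z$. This proves the claim.

Thus $\eta_C$ does not depend on $x$ and $y$. Choosing these points smoothly in $C$ shows that $\eta$ is a smooth form. Its restriction to $\Sigma_x$ is the differential of $\beta(\cdot,x)$, and the lemma follows from~\eqref{eq:loop}.
\end{proof}

\begin{prop}\label{prop:hessian}
Let $u\in\calV$.
\begin{enumerate}
\item For every $h\in L$ we have $Q_{h^*u}=Q_u$.
\item The expression $\frac{d}{dt}\big|_{t=0}Q_{\exp(tX_e)^*u}(e',e'')$ is symmetric in $e$ and $e'$.
\item If $Q_{h^*u}=0$ for every $h\in H$, then $u=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\eta$ as in Lemma~\ref{lem:eta} and set $\Phi=d\eta$. This closed $2$-form vanishes on every $\Sigma_x$. Near $C_0$, we give the chain on the line $w=a+b\zeta$ the coordinates $(a,b)\in\C^2$. In this chart the surfaces $\Sigma_x$ are affine:
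\[
\Sigma_\infty=\{b=0\},\qquad\Sigma_{(\zeta,w)}=\{a+b\zeta=w\}.
\]
The form $\Phi_{C_0}$ vanishes on each of the planes $b=0$, $a=0$ and $a+b=0$. Hence there is a real symmetric bilinear form $Q$ on $\C$ such that
\begin{equation}\label{eq:Phi}
\Phi_{C_0}\big((a,b),(a',b')\big)=Q(a,b')-Q(a',b).
\end{equation}
By Lemma~\ref{lem:eta} and Stokes' theorem, for small $e$ the number $u(\infty,o,z_e)$ is the integral of $\Phi$ over the affine triangle with vertices $(0,0)$, $(e,0)$ and $(0,e/(1+i|e|^2))$. This integral is $\frac12Q(e,e)+O(|e|^3)$. Therefore $Q=Q_u$.

The form $h^*\eta$ satisfies the conclusion of Lemma~\ref{lem:eta} for $h^*u$. So~\eqref{eq:Phi} also relates $(h^*\Phi)_{C_0}$ to $Q_{h^*u}$, for every $h\in H$.

(1) The group $L$ acts on $(a,b)$ by real matrices of determinant $1$. These preserve the right-hand side of~\eqref{eq:Phi}.

(2) The element $\exp(X_e)$ acts on chains by
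\[
(a,b)\longmapsto\left(e+\frac{a-i|e|^2b}{1+2i\bar eb},\ \frac{b}{1+2i\bar eb}\right).
\]
It sends the origin to $(e,0)$, with differential $(\dot a,\dot b)\mapsto(\dot a-i|e|^2\dot b,\dot b)$. The expression in (2) is thus the derivative at the origin, in the direction $(e,0)$, of the function $\Phi((e',0),(0,e''))$. Since $d\Phi=0$, it suffices to show that the derivative at the origin of $\Phi((e,0),(e',0))$ in the direction $(0,e'')$ is zero.

For $b\neq0$, the chain $(0,b)$ contains a point $x$ with $\zeta=i/|b|^2$. The tangent plane of $\Sigma_x$ is $\{\dot b=i|b|^2\dot a\}$, and $\Phi$ vanishes on it. Hence $\Phi_{(0,b)}((e,0),(e',0))=O(|b|^2)$, as required.

(3) The hypothesis says that $(h^*\Phi)_{C_0}=0$ for all $h\in H$. So $\Phi=0$. As $\calC$ is simply connected, $\eta$ is exact, and $u=0$ by Lemma~\ref{lem:eta}.
\end{proof}

\subsection{An invariance principle}
The inclusion $\B^2\subset\B^n$ is equivariant for the standard homomorphism $H\to G$, so $H$ acts on $Y$ on the right. For $X\in\operatorname{Lie}(H)$, we write $Xf(g)=\frac d{dt}\big|_{t=0}f(g\exp tX)$. Let $U_1$ and $U_2$ be the elements $X_e$ with $e=1$ and $e=i$, respectively.

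\begin{lemma}\label{lem:generate}
If $e\neq0$, then $\operatorname{Lie}(L)$ and $X_e$ generate $\operatorname{Lie}(H)$.
\end{lemma}

\begin{proof}
We have $E_{01}\in\operatorname{Lie}(L)$. Set $X'_e=[X_e,E_{01}]=eE_{21}-2i\bar eE_{02}$ and $W=\mathrm{diag}(i,i,-2i)$. Then $[X_e,X'_e]=2|e|^2W$ and $[W,X_e]=-3X_{ie}$. So the subalgebra in question contains $\operatorname{Lie}(L)$, $W$, $X_e$, $X_{ie}$, $X'_e$ and $X'_{ie}$. These span a space of dimension $8$.
\end{proof}

The proof of the next statement is a variant of Hopf's argument for the ergodicity of geodesic flows.

\begin{prop}\label{prop:hopf}
Let $(\mu_{jl})_{1\leq j,l\leq2}$ be a finite Borel measure on $Y$ with values in the positive semidefinite symmetric matrices. Suppose that it is $L$-invariant, and that
\begin{equation}\label{eq:codazzi}
\mu_{2l}(U_1f)=\mu_{1l}(U_2f)\qquad\text{for all } f\in C^\infty(Y),\ l=1,2 .
\end{equation}
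Then it is $H$-invariant.
\end{prop}

\begin{proof}
Set $\mu=\mu_{11}+\mu_{22}$, which we may assume to be a probability measure. Then $\mu_{jl}=\theta_{jl}\,\mu$, where the densities $\theta_{jl}$ are bounded and $L$-invariant, and $\theta_{11}+\theta_{22}=1$. Let $\mu=\int\lambda_g\,d\mu(g)$ be the ergodic decomposition for $L$.

Let $d_s=\mathrm{diag}(\exp s,\exp(-s),1)\in L$, so that $\mathrm{Ad}(d_s)U_j=\exp(-s)\,U_j$. For $\varphi\in C^\infty(Y)$, set
\[
\varphi_R(g)=\frac1R\int_0^R\varphi(gd_{-s})\,ds .
\]
Then $\|U_j\varphi_R\|_\infty\leq\|U_j\varphi\|_\infty/R$. In a unitary representation of $\mathrm{SL}_2(\R)$, a vector fixed by all the $d_s$ is fixed by the whole group (the Mautner phenomenon, see \cite[Chapter 2]{Zim}). By the mean ergodic theorem, $\varphi_R$ therefore converges in $L^2(\mu)$ to the orthogonal projection $\psi$ of $\varphi$ onto the $L$-invariant functions.

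Apply~\eqref{eq:codazzi} to $\varphi_Rf$ and let $R\to\infty$. We obtain
\[
\int_Y\psi\,\big(\theta_{2l}\,U_1f-\theta_{1l}\,U_2f\big)\,d\mu=0 .
\]
The functions $\psi$ arising in this way are dense among the $L$-invariant functions in $L^2(\mu)$. Hence, for $\mu$-almost every $g$,
\[
\theta_{2l}(g)\,\lambda_g(U_1f)-\theta_{1l}(g)\,\lambda_g(U_2f)=0 .
\]
Using a countable $C^1$-dense set of functions $f$, we may take the exceptional set to be independent of $f$. Thus $\lambda_g$ is invariant under the flows of $\theta_{2l}(g)U_1-\theta_{1l}(g)U_2$, for $l=1,2$. Since $\theta_{11}+\theta_{22}=1$, one of these two elements has the form $X_e$ with $e\neq0$. By Lemma~\ref{lem:generate}, almost every $\lambda_g$ is $H$-invariant. So is $\mu_{jl}=\int\theta_{jl}(g)\lambda_g\,d\mu(g)$.
\end{proof}

\subsection{Proof of Theorem~\ref{unique}}
Let $c\in\calZ$ satisfy $\|c\|_\infty\leq1$ and $\langle[c],P\rangle=1$. We must show that $c=c_0$. By Proposition~\ref{prop:transfer}, we know that $c^1=c_0$. For a real function $f\in C^\infty(Y)$ and $h\in G$, set
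\[
m(f)=\int_Yf\,dg,\qquad f_h(g)=f(gh^{-1}),\qquad u_f=m(f)\,c_0-c^f .
\]
Note that $h^*u_f=u_{f_h}$.

\emph{Step 1: $c^f$ is smooth.} We have $c=\delta k_0$, where $k_0(x,y)=\int c(w,x,y)\,d\nu_0(w)$ is bounded and antisymmetric. Choose $\phi\in C_c^\infty(G)$ with $f(g)=\sum_{\gamma\in\Gamma}\phi(\gamma g)$. Then $c^f=\delta k$ almost everywhere, where
\[
k(x,y)=\int_G\phi(g)\,k_0(gx,gy)\,dg .
\]
Since $G$ is transitive on pairs of distinct points, $k$ is smooth on such pairs. From now on $c^f$ denotes the smooth function $\delta k$ on $\calT$.

\emph{Step 2: the restriction of $u_f$ to $\partial\B^2$ lies in $\calV$.} By linearity we may assume that $0\leq f\leq1$. Then
\[
c^f\leq m(f),\qquad c^{1-f}\leq1-m(f),\qquad c^f+c^{1-f}=c_0 .
\]
At a positively oriented triple in a chain we have $c_0=1$, so both inequalities are equalities there. Thus $c^f$ and $m(f)c_0$ both attain their maximum $m(f)$ at such a triple, and $u_f$ vanishes there together with its differential. The same holds for negatively oriented triples, since $u_f$ is alternating.

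\emph{Step 3: the Hessian is an invariant measure.} Let $(\mu_{jl}(f))$ be the matrix, in the basis $1,i$, of the Hessian at $0$ of
\[
e\longmapsto m(f)-c^f(\infty,o,z_e).
\]
If $f\geq0$, this function is non-negative and vanishes at $0$, so the matrix is positive semidefinite. Hence $(\mu_{jl})$ is a finite measure on $Y$ with values in the positive semidefinite matrices. By definition,
\begin{equation}\label{eq:muQ}
(\mu_{jl}(f))=m(f)\,(\mu_{jl}(1))+Q_{u_f}.
\end{equation}
The functional $m$ is $H$-invariant. So part (1) of Proposition~\ref{prop:hessian} shows that $(\mu_{jl})$ is $L$-invariant, and part (2) gives~\eqref{eq:codazzi}. By Proposition~\ref{prop:hopf}, the measure $(\mu_{jl})$ is $H$-invariant.

\emph{Step 4: conclusion.} By~\eqref{eq:muQ}, we now have $Q_{h^*u_f}=Q_{u_f}$ for all $h\in H$. Applying Proposition~\ref{prop:hessian}(3) to $h_0^*u_f-u_f$, for $h_0\in H$, we see that the restriction of $u_f$ to $\partial\B^2$ is $H$-invariant. It is a bounded alternating cocycle. By Proposition~\ref{prop:transfer}, applied to any closed complex hyperbolic surface, it is a multiple of $c_0$. As it vanishes on chains, it is zero.

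This holds for every $f$. Every triple in $\calT$ has the form $hT$, with $h\in G$ and $T$ a triple in $\partial\B^2$, and $u_f(hT)=u_{f_h}(T)=0$. So $u_f=0$ on $\calT$. Equivalently, $\int_G\phi(g)\,g^*(c-c_0)\,dg=0$ for every $\phi\in C_c^\infty(G)$. Letting $\phi$ run through an approximate identity, we get $c=c_0$.\qed

\section{Proof of Theorems~\ref{main} and~\ref{local}}\label{sec:proof}

We begin with Theorem~\ref{main}. If $b_2(M)=1$, the unit ball is a segment. If $M$ carries a holomorphic $2$-form $\Omega\neq0$, then by Theorem~\ref{quadratic} the function $t\mapsto\|\kappa+t[\re\Omega]\|_\infty$ is not affine on any interval $[0,\varepsilon]$. In this case the dual norm is not polyhedral, and neither is the Gromov norm.

It remains to check that a closed complex hyperbolic surface with $h^{2,0}=0$ is a fake projective plane. We have $c_1^2=3c_2>0$, so Noether's formula gives
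\[
1-h^{1,0}+h^{2,0}=\frac{c_1^2+c_2}{12}=\frac{c_2}{3}>0 .
\]
If $h^{2,0}=0$, this forces $h^{1,0}=0$ and $c_2=3$. Hence $b_1=0$ and $b_2=1$, and Theorem~\ref{main} is proved.

\bigskip

We turn to Theorem~\ref{local}. By Proposition~\ref{prop:transfer} we have $\|P\|_1=1$. The subdifferential of the Gromov norm at $P$ is therefore
\[
\{a\in H^2(M):\ \|a\|_\infty\leq1,\ \langle a,P\rangle=1\}.
\]
Since the minimum in~\eqref{eq:dual} is attained, Theorem~\ref{unique} shows that this set is $\{\kappa\}$. A convex function on a finite-dimensional space is differentiable wherever its subdifferential is a single point. This proves (1).

For (2), recall that $\|B\|_1\geq\langle\kappa,B\rangle$ for every $B\in H_2(M)$. Suppose that equality holds, and let $\Omega\neq0$ be a holomorphic $2$-form. For all small $r\in\R$, Theorem~\ref{quadratic} gives
\[
\|B\|_1+r\langle[\re\Omega],B\rangle=\langle\kappa+r[\re\Omega],B\rangle\leq(1+C_2r^2)\|B\|_1 .
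\]
So $\langle[\re\Omega],B\rangle=0$. The same applies to $i\Omega$, and thus all holomorphic $2$-forms have zero period on $B$. They also have zero period on $P$. Under the hypothesis of (2), equality therefore fails for $B=P+tA$ whenever $t\neq0$. The function
\[
t\longmapsto\|P+tA\|_1-1-t\langle\kappa,A\rangle
\]
is then positive for $t\neq0$, and it is $o(t)$ by (1). It cannot be affine on any interval $[0,\varepsilon]$, which proves (2). Statement (3) is Proposition~\ref{prop:extremal}.

\bigskip

Finally, we prove Corollary~\ref{groups}. Let $M$ be a finite cover, of degree at least $2$, of the surface given by Lemma~\ref{lem:division}. Such a cover exists by residual finiteness, and it still contains no closed immersed totally geodesic complex curve. Its fundamental group $\Gamma$ is torsion-free and word-hyperbolic, and $M$ is a $K(\Gamma,1)$. Since $c_2(M)\geq6$, the manifold $M$ has a non-zero holomorphic $2$-form, which has a non-zero period on some rational class $A$. By Theorem~\ref{local}, the Gromov norm is not polyhedral on the rational plane spanned by $P$ and $A$, and $P$ has no extremal surface.

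\end{document}
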